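\documentclass[preprint,aps,eqsecnum]{revtex4}
\usepackage{amsmath,amssymb}

\def\Rnum{{\mathbb R}}
\def\Cnum{{\mathbb C}}
\def\g{{\mathfrak g}}
\def\la{\langle}
\def\ra{\rangle}
\def\Spin{{\rm Spin}}
\def\Proof{\noindent{\it Proof.}\ }
\def\EndProof{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Freedman-Townsend duality and the singularities of\\
harmonic maps into Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Energy minimizing maps from a three-manifold into an arbitrary compact Lie group
with a bi-invariant metric are shown to be smooth.
In higher dimensions, the singular set of a minimizing or stable stationary map
has codimension at least four, which is optimal.
As a consequence, smooth global Coulomb gauges exist on closed three-manifolds
for every compact gauge group.
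The proof uses the duality between sigma fields and Freedman-Townsend gauge fields:
the dual potential of a harmonic two-sphere is itself a variation that lowers the energy,
and it gives the sharp bound $-2$ for the lowest Jacobi eigenvalue.
The same duality provides a pointwise test for minimality,
which is passed by the cones over the Bott maps in all even dimensions $n\ge4$.
Finally, $p$-energy minimizing maps from three dimensions into $S^3$ or $SO(3)$
are shown to be regular for every $p\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

A central question about harmonic maps, or Euclidean nonlinear sigma fields,
is how the target manifold controls the singularities of energy minimizers.
By the theory of Schoen and Uhlenbeck \cite{SU1},
a minimizer is smooth outside a closed set of codimension at least three,
and for the target $S^2$ this cannot be improved \cite{BCL}.
Compact Lie groups $G$ are an especially important class of targets,
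because minimizing the $L^2$ norm of a connection along its gauge orbit
is a harmonic map problem with lower order terms.
Its regularity therefore bears on the existence of global Coulomb gauges \cite{SU1,DZ}.
Since $\pi_2(G)=0$, topology does not force singularities in three dimensions.
The problem is to decide whether they occur nevertheless.

For $SU(2)=S^3$ they do not \cite{SU2},
and this extends from minimizers to stable stationary maps \cite{HongWang,LinWang}.
For a general group, harmonic two-spheres are known to be unstable
from the theory of unitons \cite{Valli,BR}.
Regularity needs a quantitative statement, namely that
the lowest eigenvalue of the Jacobi operator lies below $-1/4$.
The best result known to us is that of Krantz \cite{Krantz},
who obtained the optimal codimension four for the compact simple groups
other than $Sp(r)$ with $r\ge8$, $G_2$, $F_4$ and $E_8$.
For the $p$-energy, which enters Cosserat elasticity through maps into $SO(3)$,
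the problem is not settled even for $S^3$.
Regularity in three dimensions was proved for $2\le p\le 32/15$ in Ref.~\cite{Gastel}
and has been extended to $p\in[2,2.642]\cup[2.961,3]$ \cite{MM,GMM},
leaving the interval in between.
(See Ref.~\cite{XinYang} for spheres of higher dimension.)

In this Letter both problems are solved.
The main result, Theorem~\ref{regularity}, is that for {\it every} compact Lie group
the singular set has codimension at least four,
so that minimizers in three dimensions are smooth.
We then obtain smooth Coulomb gauges (Theorem~\ref{coulomb}),
explicit minimizing singularities (Theorem~\ref{cones}),
and regularity for all $p\ge2$ when the target is $S^3$ or $SO(3)$ (Theorem~\ref{pthm}).

The method comes from the first order formulation of Freedman-Townsend theory \cite{FT},
in the form developed by Anco \cite{Anco} to construct exotic Yang-Mills dilaton theories.
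There a $2$-form $B$ multiplies the curvature of an auxiliary connection.
Eliminating $B$ makes the connection flat and yields a Lie group sigma field,
while eliminating the connection requires the inverse of a symmetric linear map $Y$
that depends on $B$.
Here we study the sign of $Y$ instead of inverting it.
On a two-sphere, $Y$ turns out to be negative in the mean on the gradient of $B$ itself,
and this excludes singularities.
Where $Y$ is nonnegative pointwise, it proves minimality.

\section{Preliminaries}

Let $G$ be a compact Lie group, written as a matrix group,
with a bi-invariant metric given by an invariant inner product $\la\cdot,\cdot\ra$
on its Lie algebra $\g$.
Let $M$ be a Riemannian manifold of dimension $n$.
(Indices refer to an orthonormal frame and are summed when repeated.
All spheres are round with radius one.)
A map $u:M\to G$ has the connection and energy
\begin{equation}
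K=u^{-1}du ,\qquad E(u)=\int|K|^2 ,
\end{equation}
and it is harmonic when $\nabla_iK_i=0$.
Any competitor can be written as $uw$ with $w:M\to G$.
Put $W=dw\,w^{-1}$. Then
\begin{equation}
\nabla_iW_j-\nabla_jW_i=[W_i,W_j] ,
\label{flat}
\end{equation}
and $(uw)^{-1}d(uw)=w^{-1}(K+W)w$ gives the Polyakov-Wiegmann identity \cite{PW}
\begin{equation}
E(uw)-E(u)=\int |W|^2+2\la K_j,W_j\ra .
\label{PW}
\end{equation}
For $w=e^{t\xi}$ we have $W=t\,d\xi+\frac12t^2[\xi,d\xi]+O(t^3)$,
so the coefficient of $t^2$ in \eqref{PW} is the Jacobi form
\begin{equation}
Q_u(\xi)=\int |d\xi|^2+\la K_j,[\xi,\nabla_j\xi]\ra .
\label{Q}
\end{equation}

A weakly harmonic map $u\in H^1$ is {\it stable} if $Q_u(\xi)\ge0$
for all compactly supported $\xi\in H^1\cap L^\infty$,
and {\it stationary} if it is also critical under deformations of the domain.
A minimizer has both properties.
The {\it cone} over a map $v$ on $S^{n-1}$ is $u(x)=v(x/|x|)$ on $\Rnum^n$,
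and $v$ is its {\it link}.
A cone is minimizing if it minimizes energy on every ball for its own boundary values.
We say that a map has {\it singular codimension at least four}
if it is regular outside a closed set of Hausdorff dimension at most $n-4$,
this set being discrete for $n=4$ and empty for $n\le3$.

We rely on the following standard reduction to cones on $\Rnum^3$.

\begin{proposition}\label{reduction}
Let $N$ be a closed Riemannian manifold.
A map $u:M\to N$ has singular codimension at least four in each of these cases.

(i) \cite{SU1}
The map $u$ locally minimizes $\int|du|^2+\Gamma_1(x,u)\cdot du+\Gamma_0(x,u)$,
with $\Gamma_0,\Gamma_1$ smooth,
and every minimizing cone $\Rnum^3\to N$ with smooth harmonic link is constant.

(ii) \cite{Lin99,HongWang,Hsu}
The map $u$ is stable and stationary,
every stable harmonic map $S^2\to N$ is constant,
and every stable cone $\Rnum^3\to N$ with smooth harmonic link is constant.

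(iii) \cite{HL,Luckhaus}
The domain is open in $\Rnum^n$,
the map $u$ locally minimizes $\int|du|^p$ with $2\le p<3$,
and every $p$-energy minimizing cone $\Rnum^3\to N$ with $C^1$ link is constant.

Regular means smooth in (i) and (ii), and $C^{1,\alpha}$ in (iii).
\end{proposition}

In case (ii), the hypothesis on two-spheres gives
strong $H^1$ compactness of stable stationary maps \cite{Hsu},
and the conclusion then follows by Federer's dimension reduction, as in case (i).

The stability of a cone is reduced to its link by Hardy's inequality,
\begin{equation}
\inf_{0\ne f\in C^\infty_c(0,\infty)}
\frac{\int f'^2r^{s+1}\,dr}{\int f^2r^{s-1}\,dr}=\frac{s^2}{4} .
\label{hardy}
\end{equation}

\begin{proposition}\label{link}
If the cone $u$ over a smooth harmonic map $v:S^{n-1}\to G$ is stable, $n\ge3$, then
$Q_v(\eta)\ge-\frac14(n-2)^2\int|\eta|^2$ for all smooth $\eta:S^{n-1}\to\g$.
\end{proposition}

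\Proof
The connection of $u$ has no radial component, so
$$
Q_u(f\eta)=\int f'^2r^{n-1}dr\int|\eta|^2+Q_v(\eta)\int f^2r^{n-3}dr .
$$
Now apply \eqref{hardy} with $s=n-2$.
\EndProof

The simplest example shows where a destabilizing $\eta$ should be sought.
Let $G=SU(2)$ be the unit quaternions
and let $v(\omega)=\omega$ be the equator of imaginary ones.
Then $K=-\omega\times d\omega$, which is the gradient of the function $b=\omega$
turned through a right angle.
The variation $ve^{tb}=\omega\cos t-\sin t$ slides the equator toward a pole
and has energy $8\pi\cos^2t$.
Hence $Q_v(b)=-8\pi=-2\int|b|^2$, and $-2$ is the lowest Jacobi eigenvalue of the equator.
A general group has no poles to slide toward,
but the function $b$ still makes sense as a dual potential.

\section{Dual formulation of the energy}

Regard $W$ in \eqref{PW} as an independent $1$-form,
and impose \eqref{flat} by means of a $\g$-valued $2$-form $B_{ij}=-B_{ji}$.
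This gives the first order Lagrangian
\begin{equation}
L^{1st}=|W|^2+2\la K_j,W_j\ra+\la B_{ij},\nabla_iW_j-\nabla_jW_i-[W_i,W_j]\ra .
\end{equation}
Its terms linear in $W$ form a divergence precisely when
\begin{equation}
\nabla_iB_{ij}=K_j .
\label{dual}
\end{equation}
We call such a $B$ a {\it dual potential} of $u$.
Its quadratic terms define the symmetric linear map
\begin{equation}
(Y_BW)_j=W_j-[B_{ij},W_i] ,\qquad
\la W,Y_BW\ra=|W|^2-\la B_{ij},[W_i,W_j]\ra .
\label{Y}
\end{equation}
Up to Hodge duality and sign conventions,
this is the Freedman-Townsend part of the map $Y$ in Ref.~\cite{Anco}.

\begin{proposition}\label{identity}
Let $u$ and $B$ be smooth on $M$ and satisfy \eqref{dual}.
If $w\in H^1_{loc}(M,G)$ equals the identity outside a compact set,
then, with the energies taken over that set,
\begin{equation}
E(uw)-E(u)=\int\la W,Y_BW\ra .
\label{main}
\end{equation}
For smooth compactly supported $\xi$,
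\begin{equation}
Q_u(\xi)=\int\la d\xi,Y_B\,d\xi\ra .
\label{QY}
\end{equation}
Equation \eqref{main} also holds on $\Rnum^n$, $n\ge3$,
if $u$ and $B$ are smooth only away from the origin,
provided $B$ is bounded and $K\in L^2_{loc}$.
\end{proposition}

\Proof
Since $w$ and $w^{-1}$ are bounded and lie in $H^1_{loc}$,
\eqref{flat} holds in the sense of distributions,
as is seen by smoothing the two matrix factors of $W$ separately.
As $W$ has compact support, we may pair \eqref{flat} with any smooth $2$-form $\beta$:
\begin{equation}
2\int\la\nabla_i\beta_{ij},W_j\ra=-\int\la\beta_{ij},[W_i,W_j]\ra .
\label{pair}
\end{equation}
With $\beta=B$, this turns \eqref{PW} into \eqref{main}.
Likewise, substituting \eqref{dual} into \eqref{Q} and integrating by parts gives \eqref{QY},
the second derivatives of $\xi$ dropping out because $B$ is skew.

For the last statement take $\beta=\chi_\epsilon B$,
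where $\chi_\epsilon$ vanishes for $|x|\le\epsilon$, equals one for $|x|\ge2\epsilon$,
and has $|d\chi_\epsilon|\le C/\epsilon$.
The extra term in \eqref{pair} is bounded by
$C\|d\chi_\epsilon\|_{L^2}\|W\|_{L^2}=O(\epsilon^{(n-2)/2})$.
The other terms converge by dominated convergence.
\EndProof

In two dimensions $B$ has a single component,
and so it has the same type as a variation $\xi$.

\begin{theorem}\label{eigenvalue}
For every nonconstant smooth harmonic map $v:S^2\to G$
there is a smooth nonzero function $b:S^2\to\g$ such that
\begin{equation}
Q_v(b)=-E(v)\le-2\int|b|^2 .
\label{bound}
\end{equation}
Thus the lowest Jacobi eigenvalue of $v$ is at most $-2$.
The equator in $SU(2)$ attains this bound.
\end{theorem}

\Proof
The $1$-form $K$ is coclosed and $S^2$ is simply connected.
Hence there is a smooth $b$, which we normalize by $\int b=0$,
such that in oriented orthonormal frames
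\begin{equation}
K_1=-\nabla_2b ,\qquad K_2=\nabla_1b .
\end{equation}
This says that $B_{12}=b$ is a dual potential.
It also gives
$$
|db|^2=|K|^2 ,\qquad [\nabla_1b,\nabla_2b]=[K_1,K_2] ,
$$
and therefore, at each point,
\begin{equation}
\la db,Y_B\,db\ra=\la K,Y_BK\ra .
\end{equation}
The left side integrates to $Q_v(b)$ by \eqref{QY}.
For the right side, apply \eqref{main} with $w=v^{-1}$.
Then $W=-K$ and $vw$ is constant, so $\int\la K,Y_BK\ra=-E(v)$.
Finally, the first nonzero eigenvalue of the Laplacian on $S^2$ is $2$,
whence $E(v)=\int|db|^2\ge2\int|b|^2$.
\EndProof

The function $b$ is classical.
It solves $\Delta b=-[\nabla_1b,\nabla_2b]$,
which is the pseudodual chiral model \cite{ZM}
and underlies H\'elein's regularity theory in two dimensions \cite{Helein}.
What matters here is that it can be used as a variation of $v$.

\begin{theorem}\label{regularity}
Let $G$ be any compact Lie group with any bi-invariant metric.
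Every locally minimizing map $M\to G$, and every stable stationary harmonic map $M\to G$,
has singular codimension at least four.
In particular, these maps are smooth if $\dim M=3$
and have isolated singularities if $\dim M=4$.
The same holds for minimizers with the lower order terms of Proposition~\ref{reduction}(i).
\end{theorem}

\Proof
By Theorem~\ref{eigenvalue}, a nonconstant harmonic map $S^2\to G$ is unstable.
Since $-2<-\frac14$, Proposition~\ref{link} with $n=3$ shows that
its cone is also unstable, and so is not minimizing.
Proposition~\ref{reduction}(i) and (ii) now apply.
\EndProof

\section{Geometrical applications}

We now turn to gauge fixing, to the singularities that do occur when $n\ge4$,
and to the $p$-energy.

\subsection{Coulomb gauges}

Minimizers of the $L^2$ norm along a gauge orbit are known to exist
among $H^1$ gauge transformations \cite{DZ}.
In three dimensions they are in fact smooth.

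\begin{theorem}\label{coulomb}
Let $A,A_0$ be smooth connections on a principal bundle over a closed Riemannian three-manifold,
with any compact structure group $G$.
The infimum of $\|g^*A-A_0\|_{L^2}$ over $H^1$ gauge transformations $g$ is attained.
Every minimizer is smooth and satisfies $d_{A_0}^*(g^*A-A_0)=0$.
\end{theorem}

\Proof
In a local trivialization, $|g^*A-A_0|^2$ equals
\begin{equation}
|g^{-1}dg|^2+2\la g^{-1}dg,\,g^{-1}Ag-A_0\ra+|g^{-1}Ag-A_0|^2 .
\label{gaugefix}
\end{equation}
A minimizing sequence is therefore bounded in $H^1$.
Along a subsequence, $g$ converges almost everywhere and $g^*A-A_0$ converges weakly in $L^2$,
so the limit is a minimizer.
The integrand \eqref{gaugefix} has the form required in Proposition~\ref{reduction}(i),
and Theorem~\ref{regularity} gives smoothness.
Put $a=g^*A-A_0$. Varying $g$ to $ge^{t\xi}$ yields
$0=\int\la a,d_{A_0}\xi+[a,\xi]\ra=\int\la a,d_{A_0}\xi\ra$.
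\EndProof

Thus every gauge orbit has a smooth representative in absolute Coulomb gauge.
The minimizer $g$ need not be homotopic to the identity.

\subsection{Minimizing cones}

For $\g$ nonabelian, singularities must occur in four dimensions because $\pi_3(G)\ne0$.
This argument does not identify any of them, but \eqref{main} does:
a map is minimizing as soon as it has a dual potential with $Y_B\ge0$.
(The test is related to Lin's null Lagrangian proof for $x/|x|$ \cite{Lin87}
and to Brenier's concave dual for the Euler equations \cite{Brenier}.)

Let $n\ge3$, let $\gamma_i$ be Clifford generators with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$,
and put $\gamma_{ij}=\frac12[\gamma_i,\gamma_j]$.
A homomorphism $\rho:\Spin(n)\to G$ defines the cone
\begin{equation}
u_\rho(x)=\rho(\gamma_n\,\omega_i\gamma_i) ,\qquad \omega=x/|x| .
\end{equation}
With $T_{ij}=\rho_*(\gamma_{ij})$, introduce the symmetric operator $S$ on $\Rnum^n\otimes\g$ given by
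\begin{equation}
(SV)_j=\tfrac12[T_{ij},V_i] ,\qquad \la V,SV\ra=\tfrac12\la T_{ij},[V_i,V_j]\ra ,
\end{equation}
and let $m$ be its least eigenvalue.

\begin{theorem}\label{cones}
If $m\ge-(n-2)$, then $u_\rho$ is minimizing.
If $n-1+2m<-\frac14(n-2)^2$, then $u_\rho$ is unstable.
For $n=4$ these conditions are complementary,
so $u_\rho$ is minimizing if and only if it is stable, if and only if $m\ge-2$.
\end{theorem}

\Proof
The connection of $u_\rho$ is $K_j=x_iT_{ij}/|x|^2$.
It is homogeneous of degree $-1$ and satisfies $x_jK_j=0$ and $\partial_jK_j=0$.
Hence $u_\rho$ is harmonic and $\partial_i(x_iK_j-x_jK_i)=(n-2)K_j$.
Since $T_{ij}$ is constant, a bounded dual potential is
\begin{equation}
B_{ij}=\frac{2(x_iK_j-x_jK_i)-T_{ij}}{2(n-2)}=-\frac{R_{ik}R_{jl}T_{kl}}{2(n-2)} ,
\end{equation}
where $R_{ij}=\delta_{ij}-2\omega_i\omega_j$ is the reflection along $\omega$.
Writing $V_i=R_{ij}W_j$, we get
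\begin{equation}
\la W,Y_BW\ra=|V|^2+\frac{\la V,SV\ra}{n-2}\ge\Big(1+\frac{m}{n-2}\Big)|W|^2 .
\end{equation}
If $u'$ is an $H^1$ competitor on a ball,
then $w=u_\rho^{-1}u'$ lies in $H^1$ and extends by the identity.
The first claim thus follows from Proposition~\ref{identity}.

For the second claim, take $SV=mV$ with $V\neq0$, and put $\eta=\omega_iV_i$.
Let $c=|S^{n-1}|/n$, so that $\int\omega_i\omega_k=c\,\delta_{ik}$.
Then $\int|\eta|^2=c|V|^2$ and $\int|d\eta|^2=(n-1)c|V|^2$.
As $K$ is tangent to the sphere,
$$
\int\la K_j,[\eta,\nabla_j\eta]\ra=\int\omega_i\omega_k\la T_{ij},[V_k,V_j]\ra=2mc|V|^2 .
$$
So the link has Jacobi form $(n-1+2m)\int|\eta|^2$ at $\eta$, and Proposition~\ref{link} applies.
\EndProof

The number $m$ is computed from the Casimir operator $C=-\sum_{i<j}(\frac12\gamma_{ij})^2$,
which has the value $n-1$ on $\Rnum^n$.
Expanding $C$ on the tensor product gives
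\begin{equation}
2S=C_{\Rnum^n\otimes\g}-C_\g-(n-1) ,
\label{casimir}
\end{equation}
where $\Spin(n)$ acts on $\g$ through ${\rm Ad}\circ\rho$.

First let $n=4$, so $\Spin(4)=SU(2)\times SU(2)$.
On the representation with spins $(j_1,j_2)$ we have $C=2j_1(j_1+1)+2j_2(j_2+1)$,
and $\Rnum^4$ has spins $(\frac12,\frac12)$.
By \eqref{casimir}, the corresponding eigenvalues of $S$ are $s_1+s_2$,
where $s_a=j_a$, or $s_a=-j_a-1$ if $j_a>0$.
Hence $u_\rho$ is minimizing exactly when every constituent of $\g\otimes\Cnum$
has the type $(j,0)$ or $(0,j)$ with $j\le1$.

This holds if $\rho$ factors through the $SU(2)$ of a long root,
since the coroot then has only the eigenvalues $0,\pm1,\pm2$ on $\g\otimes\Cnum$.
Every $G$ with nonabelian $\g$ therefore has an explicit singular minimizer on $\Rnum^4$.
Extended trivially to $\Rnum^4\times\Rnum^{n-4}$, it stays minimizing by Fubini's theorem,
so Theorem~\ref{regularity} is optimal for all these groups and all $n\ge4$.
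The criterion is also met by $k$ copies of the doublet in $SU(N)$, $2k\le N$,
for which the link has degree $\pm k$ in $\pi_3(SU(N))$.
For $SU(2)$, by contrast, minimizing cones have degree $\pm1$ \cite{Nakajima}.

Next let $n\ge4$ and consider the representation $\Lambda^k$, on which $C=k(n-k)$.
For $1\le k\le n-1$, the product $\Rnum^n\otimes\Lambda^k$ is the sum of
$\Lambda^{k+1}$, $\Lambda^{k-1}$, and a summand on which $C=k(n-k)+n+1$.
The eigenvalues of $S$ are accordingly $-k$, $-(n-k)$ and $1$.
They are all at least $-(n-2)$ when $2\le k\le n-2$, and $S=0$ for $k=0,n$.

For $G=\Spin(n)$ only $k=2$ occurs.
For even $n$ and $\rho$ a half-spin representation in $G=U(2^{n/2-1})$,
the space $\g\otimes\Cnum$ is a quotient of the complexified even Clifford algebra,
so only even $k$ occur.
In the latter case the link of $u_\rho$ is the Bott map,
which generates $\pi_{n-1}$ of the stable unitary group \cite{ABS}.
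We have proved the following.

\begin{proposition}
The cone $\gamma_n\,\omega_i\gamma_i$ is minimizing in $\Spin(n)$ for all $n\ge4$.
For even $n\ge4$, the cone over the Bott map $S^{n-1}\to U(2^{n/2-1})$ is minimizing.
\end{proposition}

The first cone takes its values in a round sphere $S^{n-1}\subset\Spin(n)$,
so this contains Lin's theorem \cite{Lin87} on $x/|x|$ for $n\ge4$.

\subsection{$p$-harmonic maps}

A $C^1$ map $v:S^2\to S^k\subset\Rnum^{k+1}$ is $p$-harmonic, $p\ge2$, if weakly
\begin{equation}
{\rm div}(\sigma\nabla v)+\sigma|dv|^2v=0 ,\qquad \sigma=|dv|^{p-2} .
\label{peq}
\end{equation}
The weight $\sigma$ spoils the pointwise identity used in Theorem~\ref{eigenvalue}.
The conservation law behind \eqref{dual} survives, however,
and for spheres it gives a sharp energy gap.
We combine an angle argument of Solomon \cite{Solomon} with Crofton's formula.

\begin{proposition}\label{gap}
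Every nonconstant $C^1$ solution $v:S^2\to S^k$ of \eqref{peq}, $k\ge3$,
has area at least $4\pi$, counted with multiplicity.
Hence $\int|dv|^2\ge8\pi$.
\end{proposition}

\Proof
For a $2$-plane $\Pi\subset\Rnum^{k+1}$ with orthonormal basis $a,a'$,
put $\zeta=a\cdot v+i\,a'\cdot v$.
Testing \eqref{peq} with multiples of the rotation field of $\Pi$ shows that the current
$J=\sigma\,{\rm Im}(\bar\zeta\nabla\zeta)$ is weakly divergence free.

Suppose $\zeta$ has no zero. Then $\zeta=|\zeta|e^{i\theta}$ with $\theta\in C^1(S^2)$, and
$$
0=\int J\cdot\nabla\theta=\int\sigma|\zeta|^2|d\theta|^2 .
$$
Where $\sigma$ vanishes, so do $dv$ and $d\theta$. Hence $\theta$ is constant,
which means that $\Pi$ contains a nonzero vector orthogonal to the image of $v$.
That image spans at least two dimensions, so such planes form a null set.

The pairs $(x,\Pi)$ with $v(x)\perp\Pi$ form a $C^1$ manifold of dimension $2(k-1)$,
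which is the dimension of the Grassmannian of $2$-planes.
By Sard's theorem for the projection to $\Pi$,
all zeros of $\zeta$ are nondegenerate for almost every $\Pi$.
Their signed count is zero, since $\zeta$ maps a closed surface to $\Cnum$.
Therefore $\zeta$ has at least two zeros for almost every $\Pi$.

By Crofton's formula \cite{Santalo},
the area of $v$ is $2\pi$ times the mean number of zeros of $\zeta$.
The area is thus at least $4\pi$, and $|dv|^2\ge2|\nabla_1v\wedge\nabla_2v|$ gives the last claim.
\EndProof

\begin{theorem}\label{pthm}
Let $N$ be $S^k$, $k\ge3$, or a quotient of it by a free isometric action of a finite group,
such as $SO(3)$.
For $2\le p<3$, every local minimizer of $\int|du|^p$ from a domain in $\Rnum^n$ into $N$
has singular codimension at least four.
For $n=3$, local minimizers are $C^{1,\alpha}$ for every $p\ge2$.
\end{theorem}

\Proof
The case $p\ge n=3$ is contained in Ref.~\cite{HL}, so let $2\le p<3$.
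By Proposition~\ref{reduction}(iii), it suffices to exclude
a nonconstant minimizing cone $u$ on $\Rnum^3$ with $C^1$ link $v$.
Since $S^2$ is simply connected, we may lift $v$ to $S^k$,
and the variations below descend to $N$.

We use the averaging of Ref.~\cite{SU2}.
For a unit vector $e\in\Rnum^{k+1}$ and $f=f(r)\in C^\infty_c(0,\infty)$, put
$u_t=(u+tfe)/|u+tfe|$ and $h=e\cdot u$.
Because $u$ has no radial derivative,
$$
|du_t|^2=|du|^2\big(1-2tfh+t^2f^2(4h^2-1)\big)+t^2\big(f'^2(1-h^2)-f^2|dh|^2\big)+O(t^3) .
$$
The function $|\cdot|^p$ is $C^2$, so the energy can be expanded to second order under the integral.
Sum the coefficient of $t^2$ in $|du_t|^p$ over an orthonormal basis of vectors $e$,
using $\sum h^2=1$ and $\sum|dh|^2=|du|^2$.
Minimality gives
\begin{equation}
0\le\int_{\Rnum^3}|du|^{p-2}\big(kf'^2-(k-p)f^2|du|^2\big) .
\end{equation}
Now $|du|=|dv|/r$, so \eqref{hardy} with $s=3-p$ yields
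\begin{equation}
\int|dv|^p\le\frac{k(3-p)^2}{4(k-p)}\int|dv|^{p-2}\le\frac34\int|dv|^{p-2} ,
\label{pupper}
\end{equation}
where we used $k/(k-p)\le3/(3-p)$ and $3-p\le1$.
On the other hand, $|dv|^2$ and $|dv|^{p-2}$ are both nondecreasing functions of $|dv|$.
Chebyshev's integral inequality and Proposition~\ref{gap} therefore give
\begin{equation}
\int|dv|^p\ge\frac1{4\pi}\int|dv|^2\int|dv|^{p-2}\ge2\int|dv|^{p-2} .
\end{equation}
As $v$ is nonconstant, this contradicts \eqref{pupper}.
\EndProof

\section{Concluding remarks}

The optimal size of the singular set of minimizing and stable stationary harmonic maps
has been determined for all compact Lie groups with bi-invariant metrics.
The estimate responsible, Theorem~\ref{eigenvalue}, uses only the invariance of the inner product on $\g$,
which is why its constant is independent of the type and rank of the group.
The identity \eqref{main} accounts for both sides of the result.
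It excludes singularities in three dimensions,
where the dual potential of the link is an admissible variation,
and it exhibits them in four dimensions, where $Y_B$ can be nonnegative.

Several questions are not answered here.
We have classified the minimizing cones on $\Rnum^4$ only within the family $u_\rho$,
and we do not know whether there are others up to isometries.
For $2<p<3$ the argument covers spherical targets but not groups of higher rank.
Finally, the duality of Ref.~\cite{Anco} applies to all left-invariant metrics,
and it would be of interest to find for which of them Theorem~\ref{regularity} remains true.

\end{document}
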